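\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\cK{{\cal K}}\def\cO{{\cal O}}\def\cP{{\cal P}}\def\cC{{\cal C}}
\def\cR{{\cal R}}\def\cT{{\cal T}}
\newcommand{\CC}{{\mathbb C}}\newcommand{\RR}{{\mathbb R}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\re}{\operatorname{Re}}
\newcommand{\proof}{\noindent\textbf{Proof:} }
\newcommand{\finproof}{\hfill\rule{5pt}{5pt}\medskip}
\begin{document}

\begin{center}
{\Large \textsf{Hydrodynamic Limit of the Delta Interacting\\ Fermi Gas with Yangian Symmetry}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We derive nested generalized hydrodynamics from the Schr\"odinger equation for one dimensional fermions with $n$ internal states and repulsive delta interaction (the Gaudin--Yang--Sutherland model). The result holds for every $n\ge2$, every positive coupling and all macroscopic times, and for all initial states of extensive energy and size. Neither local equilibrium nor the string hypothesis is assumed. The strings are constructed from the Yangian symmetry, as operators.
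\end{abstract}
MSC number: 81R12, 82C10, 82C23

\section*{Introduction}

The Hamiltonian
\[
H=-\sum_{j=1}^N\frac{\partial^2}{\partial z_j^2}+2c\sum_{i<j}\delta(z_i-z_j),\qquad c>0,
\]
for $N$ fermions with $n$ internal states was the first to be treated by the nested Bethe ansatz \cite{GYS}. It commutes with the Yangian $Y(n)$ \cite{MW}. It belongs to the family constructed by Caudrelier and Cramp\'e \cite{CC}, who conclude by proposing to solve such models by means of their symmetry algebra.

For large $N$, the motion is expected to obey generalized hydrodynamics \cite{GHD}. For $H$, this is an infinite system, with one equation for the particles and one for each kind of bound state, or string, of spin waves \cite{YG}. Its usual derivation assumes both local relaxation and the string hypothesis \cite{Tak}. Hydrodynamic limits of this type have been proved for classical systems: hard rods, the box-ball system and the Toda lattice \cite{BDS,CS,AN}. In the quantum case, an exact transport equation is known for the Calogero model \cite{BE}. Doyon and H\"ubner \cite{DH} have proposed routes for the scalar Bose gas and listed the missing steps. We know of no published derivation for a quantum gas with non-diagonal scattering.

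In this article we prove the hydrodynamic limit for $H$ (theorem \ref{main}). The main idea is to use the Yangian itself rather than a commutative subalgebra. The reducible modules behind the fusion relations do not split. The off-diagonal block of their monodromy matrix is a conserved operator, and it records \emph{where} the strings of a given kind are, measured in the space available to them. Together with the asymptotic positions of the particles, these operators determine the macroscopic state at all times.

Several ingredients have antecedents. For the Heisenberg chain, our charges are those of \cite{IMP}, and their relation to string densities was obtained in \cite{IQDB} from the string hypothesis. The integrated form of the hydrodynamic equations comes from \cite{DSY,HD}. The scalar relation between true and asymptotic positions is in \cite{DH}.

Section \ref{alg} constructs the string operators for a spin chain. Section \ref{real} realizes them on wave functions and shows that they are insensitive to cutting the gas into pieces. Section \ref{eqs} studies the hydrodynamic equations, and section \ref{limit} proves the limit. By rescaling lengths we set $c=1$.

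\section{Charges and strings of $Y(n)$}\label{alg}

A chain $A$ is an ordered set of at most $N$ sites. Site $j$ carries a copy of $\CC^n$ and a real rapidity $k_j$. We write $AB$ for $A$ followed by $B$. The symbols $O$ and $o$ refer to the operator norm as $N\to\infty$. They are \emph{uniform in the chains, the rapidities and the real spectral parameters}, but may depend on auxiliary modules and test functions. The normalized trace over an auxiliary space is denoted $\tr$. We set
\[
K_p(u)=\frac{p}{2\pi(u^2+p^2/4)},\qquad \mathsf s(u)=\frac1{2\cosh\pi u}.
\]
Their Fourier transforms are $e^{-p|\omega|/2}$ and $1/(2\cosh\frac\omega2)$.

\subsection{Monodromy matrices}

For $1\le a\le n-1$ and $s\ge1$, let $V_{a,s}$ be the irreducible $U(n)$-module whose diagram has $a$ rows of length $s$. On $V_{a,s}\otimes\CC^n$, the operator $\sum E_{ij}\otimes E_{ji}$ has the eigenvalues $s$ and $-a$, with projectors $\Pi^+$ and $\Pi^-$. Put
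\[
R_{a,s}(u)=\Pi^++\frac{u-i(a+s)/2}{u+i(a+s)/2}\,\Pi^- .
\]
We add the scalars $R_{0,s}(u)=\frac{u-is/2}{u+is/2}$ and $R_{n,s}=R_{a,0}=1$. Omitting the indices $a,s$ and labelling the auxiliary space by $0$, the monodromy matrix of $A=(j_1,\dots,j_m)$ is
\[
M^A(\lambda)=R_{0j_m}(\lambda-k_{j_m})\cdots R_{0j_1}(\lambda-k_{j_1}).
\]
Up to scalar factors, its entries represent elements of $Y(n)$. One has $M^{AB}=M^BM^A$ and $M(\lambda)^\dagger=M(\bar\lambda)^{-1}$. We use three known facts, in which subscripts label auxiliary spaces.

\smallskip\noindent(F1) \cite{KRS,NT} For any two of these modules there is a rational matrix $\cR(u)$, unitary for real $u$, such that
$\cR(\lambda-\mu)M_1(\lambda)M_2(\mu)=M_2(\mu)M_1(\lambda)\cR(\lambda-\mu)$.

\smallskip\noindent(F2) \cite{KRS,Mac} For two copies of $V=V_{a,s}$, this relation can be written
\begin{equation}\label{RTT}
G(\lambda-\mu)M_1(\lambda)M_2(\mu)=M_1(\mu)M_2(\lambda)G(\lambda-\mu).
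\end{equation}
The module $V\otimes V$ is multiplicity free. Its components are labelled by the diagrams $\kappa$ with at most $\min(a,n-a)$ rows and $s$ columns, and $G(u)$ acts on them by
$\prod_{(p,q)\in\kappa}\frac{s+p-q+iu}{s+p-q-iu}$.

\smallskip\noindent(F3) (Fusion relation \cite{KNS,NT}.) The representation $M_1(\lambda\pm\frac i2)M_2(\lambda\mp\frac i2)$ has two composition factors. Up to conjugation by constant matrices, they are the products $M_{a+1,s}(\lambda)M_{a-1,s}(\lambda)$ and $M_{a,s+1}(\lambda)M_{a,s-1}(\lambda)$, taken in distinct auxiliary spaces. The first is carried by the components with $\kappa_1=s$.

\subsection{Charges}

Define
\[
D^A(\lambda)=\frac1{2\pi i}M^A(\lambda)^{-1}\partial_\lambda M^A(\lambda),\qquad X^A(\lambda)=\tr D^A(\lambda).
\]
Then $D(\lambda)^\dagger=D(\bar\lambda)$, a single site gives $D^j=K_{a+s}(\lambda-k_j)\Pi^-$, and
\begin{equation}\label{cocD}
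D^{AB}=D^A+(M^A)^{-1}D^BM^A .
\end{equation}

\begin{lemma}\label{charges}
For real spectral parameters:

(i) $0\le X^A_{a,s}(\lambda)\le\sum_{j\in A}K_{a+s}(\lambda-k_j)$.

(ii) $D=X+O(1)$, and $X^{AB}=X^A+X^B+O(1)$.

(iii) $[X^A_{a,s}(\lambda),M^A_{a',s'}(\mu)]=O(1)$.

(iv) $\partial_\lambda X=O(N)$, and $M(\lambda-\epsilon)=M(\lambda)e^{-2\pi i\epsilon X(\lambda)}+o(1)$ if $\epsilon=O(1/N)$.

(v) $[X^A_{a,s}(\lambda),X^B_{a',s'}(\mu)]=o(N^2)$ if $A$ and $B$ are intervals of one chain.
\end{lemma}
\proof Statement (i) follows from (\ref{cocD}). Differentiating (\ref{RTT}) at $\lambda=\mu$, where $G(0)=1$, gives
\[
M_1^{-1}M_1'-M_2'M_2^{-1}=M_2G'(0)M_2^{-1}-M_1^{-1}G'(0)M_1=O(1).
\]
Taking the trace over space $2$, we see that $D$ acts trivially on its auxiliary space up to $O(1)$. With (\ref{cocD}), this proves (ii). The logarithmic derivative in $\lambda$ of (F1) gives $M_2^{-1}D_1M_2=\cR^{-1}D_1\cR+O(1)$, whence (iii).

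Next, $D=\sum_j(M^{<j})^{-1}D^jM^{<j}$. The derivative of the $j$th term is unitarily conjugate to
$\partial_\lambda D^j+2\pi i[D^j,M^{<j}D^{<j}(M^{<j})^{-1}]$.
This is $O(1)$ by (ii) and (iii), since $X^{<j}$ commutes with $D^j$. Thus $\partial_\lambda D=O(N)$, and integrating $M'=2\pi iMD$ gives (iv). For (v), cut the chain into $O(\sqrt N)$ blocks of length at most $\sqrt N$, compatible with $A$ and $B$. By (ii), the commutator is $O(N^{3/2})$. \finproof

\subsection{String operators}

Guided by \cite{IQDB}, we define the densities of strings and of available states as the self-adjoint operators
\begin{align*}
\sigma_{a,s}(\lambda)&=X_{a,s}(\lambda+\tfrac i2)+X_{a,s}(\lambda-\tfrac i2)-X_{a,s+1}(\lambda)-X_{a,s-1}(\lambda),\\
\sigma^t_{a,s}(\lambda)&=X_{a+1,s}(\lambda)+X_{a-1,s}(\lambda)-X_{a,s+1}(\lambda)-X_{a,s-1}(\lambda).
\end{align*}
The function $X_{a,s}$ is rational, regular for $|{\rm Im}\,\lambda|<1$, and decays at infinity. Hence
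\begin{equation}\label{deconv}
X_{a,s}=\mathsf s*(\sigma_{a,s}+X_{a,s+1}+X_{a,s-1}).
\end{equation}

\begin{lemma}\label{strings}
Fix $a,s$. There is a constant $C$ such that $-C\le\sigma^A(\lambda)\le\sigma^{t,A}(\lambda)+C$ for all real $\lambda$. Moreover, there is a matrix $F^A(\lambda)$, whose entries are fixed linear combinations of those of $D^A(\lambda+\frac i2)$, such that
\begin{gather}
F^{AB}=F^A+(U_Q^A)^{-1}F^BU_S^A,\label{cocF}\\
F^A=O(|A|^{1/2}),\qquad\partial_\lambda F^A=O(|A|^{3/2}),\label{sizeF}\\
\int g\,(F^{AB})^\dagger F^A\,d\lambda=4\pi\int g\,\sigma^A\,d\lambda+o(N)\qquad(g\in L^1(\RR)).\label{orth}
\end{gather}
Here $U_Q$ and $U_S$ are unitary and conjugate, by constant matrices, to $M_{a+1,s}M_{a-1,s}$ and $M_{a,s+1}M_{a,s-1}$ respectively.
\end{lemma}
\proof For $\tau=\pm1$ and small $\varepsilon>0$, put $\beta=\tau(\frac12-\varepsilon)$ and
$\cT=M_1(\lambda+i\beta)M_2(\lambda-i\beta)$.
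By (\ref{RTT}),
\begin{equation}\label{unit}
\cT^\dagger\,\Gamma\,\cT=\Gamma,
\end{equation}
where $\Gamma=G(2i\beta)$ if $\tau=1$ and $\Gamma=\varepsilon G(2i\beta)$ if $\tau=-1$. By (F2), $\Gamma$ is positive. At $\varepsilon=0$ it has a simple zero on a subspace $S$ and is invertible on $Q=S^\perp$. The subspace $S$ consists of the components with $\kappa_1=s$ if $\tau=1$, and of the others if $\tau=-1$. After rescaling the scalar product on each component, we have $\Gamma=\varepsilon+\varepsilon^2\gamma+\cdots$ on $S$ and $\Gamma=1+\cdots$ on $Q$.

We expand (\ref{unit}) at $\varepsilon=0$, with a dot for $\partial_\varepsilon$. Orders zero and one show that, at $\varepsilon=0$,
\begin{equation}\label{block}
\cT=\begin{pmatrix}U_S&U_SF^\dagger\\0&U_Q\end{pmatrix},\qquad F:=-U_Q^{-1}\dot\cT_{QS},
\end{equation}
with $U_S$, $U_Q$ unitary. These two blocks are identified by (F3). The $SS$ block at order two reads
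$2\re(U_S^{-1}\dot\cT_{SS})+F^\dagger F=\gamma-U_S^{-1}\gamma U_S$.
Thus $\Xi=\cT^{-1}\dot\cT$ satisfies
\[
\Xi_{QS}=-F,\qquad \Xi_{SS}=U_S^{-1}\dot\cT_{SS}+F^\dagger F,\qquad2\re\Xi_{SS}=F^\dagger F+O(1).
\]
On the other hand, $\Xi=-i\tau\cT^{-1}\partial_\lambda\cT-4\pi\tau D_2$, where $D_2=D(\lambda-\frac{i\tau}2)$ acts in space $2$. Therefore
\begin{equation}\label{FF}
F=4\pi\tau(D_2)_{QS},\qquad
F^\dagger F=4\pi\tau\Big(\frac{U_S^{-1}\partial_\lambda U_S}{2\pi i}-2\re(D_2)_{SS}\Big)+O(1).
\end{equation}
By lemma \ref{charges}(ii),(iii), the first term in the bracket is, up to $O(1)$, the sum of the charges of the two factors of $U_S$. By Schur's lemma, $\tr(D_2)_{SS}=X(\lambda-\frac{i\tau}2)$. Hence, up to $O(1)$,
\[
\tr F^\dagger F=4\pi(\sigma^t-\sigma)\quad(\tau=1),\qquad \tr F^\dagger F=4\pi\sigma\quad(\tau=-1).
\]
This proves both inequalities, and then $F^A=O(|A|^{1/2})$.

From now on $\tau=-1$. Relation (\ref{cocF}) follows from $\cT^{AB}=\cT^B\cT^A$ and (\ref{block}). It shows that the derivative of $F^A$ with respect to the argument of a single site $j$ is $O(1+\|F^{>j}\|)$. Summing over $j$ completes (\ref{sizeF}).

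We claim that only scalars $Z\in End(V)$ satisfy $(1\otimes Z)S\subset S$. Such $Z$ form a unital algebra normalized by $SU(n)$. Its radical vanishes because $V$ is irreducible, and it is then simple because $SU(n)$ is connected. It therefore defines a factorization $V=V'\otimes V''$ of $SU(n)$-modules. A tensor product of two nontrivial modules is reducible, so the algebra is $\CC$ or $End(V)$. The second case would force $S=0$ or $Q=0$, and the claim follows.

By the claim and (\ref{FF}), the traceless part of $D_2$ is a linear function of $F$. So $D_2=X(\lambda+\frac i2)+O(\sqrt N)$, and $F^\dagger F=4\pi\sigma+O(\sqrt N)$. Now (\ref{cocD}) can be written $D_2^{AB}=D_2^A+(\cT^A)^{-1}D_2^B\cT^A$. Its $SS$ block gives
\[
(F^A)^\dagger(F^{AB}-F^A)=4\pi\,(X^{AB}-X^A-X^B)(\lambda+\tfrac i2)+O(\sqrt N).
\]
Integrate against a translated Gaussian and shift the contour by $-i/2$. By lemma \ref{charges}(ii), the result is $O(\sqrt N)$. The left hand side is $O(N)$ pointwise, and these Gaussians span a dense subspace of $L^1$. Taking adjoints, we obtain (\ref{orth}). \finproof

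For $f\in C_c(\RR)$ and $\eta\in\RR$, we attach to the whole chain the operator
\begin{equation}\label{Oas}
\cO_{a,s}(f,\eta)=\frac1{4\pi N}\int f(\lambda)\,\tr\Big[F(\lambda)^\dagger F\Big(\lambda-\frac\eta{2\pi N}\Big)\Big]d\lambda .
\end{equation}
The main result of this section says that $\cO_{a,s}$ is a Fourier transform of the distribution of the strings along the chain.

\begin{theorem}\label{spin}
Let $\emptyset=A_0\subset\dots\subset A_r$ be initial segments, with $r$ fixed, $A_r$ the whole chain and $|A_b\setminus A_{b-1}|\le\delta N$. Then
\begin{equation}\label{blocks}
\cO_{a,s}(f,\eta)=\frac1N\sum_{b=1}^r\int f\,\big(\sigma^{A_b}-\sigma^{A_{b-1}}\big)\,
e^{i\eta\,\sigma^{t,A_{b-1}}/N}\,d\lambda+O(\sqrt\delta)+o(1),
\end{equation}
where the constant in $O(\sqrt\delta)$ does not depend on $r$.
\end{theorem}
\proof Write $F=\sum_bF_b$ with $F_b=F^{A_b}-F^{A_{b-1}}=U_Q^{-1}F^{B_b}U_S$. Here $B_b=A_b\setminus A_{b-1}$, and $U_Q$, $U_S$ belong to $A_{b-1}$. Let $\epsilon=\eta/2\pi N$. By (\ref{sizeF}), replacing every $F^{B_b}(\lambda-\epsilon)$ by $F^{B_b}(\lambda)$ costs $O(\sqrt{\delta N})$ in total. The shifts in $U_Q$ and $U_S$ produce exponentials of charges of $A_{b-1}$, by lemma \ref{charges}(iv). These commute with $F^{B_b}$, and parts (iii) and (v) of that lemma allow us to collect them on the right:
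\[
F(\lambda-\epsilon)=\sum_bF_b(\lambda)\,e^{i\eta\,\sigma^{t,A_{b-1}}(\lambda)/N}+O(\sqrt{\delta N})+o(\sqrt N).
\]
The exponentials are uniformly Lipschitz in $\lambda$. Approximate them by step functions and apply (\ref{orth}). \finproof

\section{Realization on wave functions}\label{real}

\subsection{The Bethe transform}

Let $\mathfrak L=L^2(\RR^N)\otimes(\CC^n)^{\otimes N}$. The physical states are its antisymmetric elements, but we shall need all of $\mathfrak L$. Write
\begin{equation}\label{R}
R(u)=R_{1,1}(u)=1-2\Pi^-\int_0^\infty e^{iut-t}dt .
\end{equation}
Let $\cK$ be the space of families $(\Psi_w)$ of square integrable functions $\Psi_w(k_1,\dots,k_N)\in(\CC^n)^{\otimes N}$, indexed by the orderings $w$ of $\{1,\dots,N\}$ and subject to the following rule. If $w'$ is obtained from $w$ by moving $i$ past its right neighbour $j$, then
\[
\Psi_{w'}=R_{ij}(k_i-k_j)\Psi_w .
\]
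By the Yang--Baxter equation and unitarity, any one component can be chosen freely, and all components have the same norm. The monodromy matrix of an interval of $w$ intertwines the reorderings inside this interval. In particular, the $\cO_{a,s}$ are well defined operators on $\cK$. So is $X^A$ for any subset $A$ placed first.

Let $C_w\subset\RR^N$ be the chamber in which the positions increase along $w$. For $\phi\in\mathfrak L$ supported in $C_w$, let $W\phi\in\cK$ be the family whose $w$ component is $(2\pi)^{-N/2}\int e^{-ik\cdot z}\phi(z)dz$. Extend $W$ by linearity.

By (\ref{R}), passing from the ordering $w'$ to the ordering $w$ is, in position space, a superposition of translations by $-\sum t_{ij}(e_i-e_j)$ with $t_{ij}\ge0$. The sum runs over the pairs with $i$ before $j$ in $w'$ and after $j$ in $w$. Suppose that $z\in C_w$, $z'\in C_{w'}$ and
\begin{equation}\label{cone}
d:=z-z'=u-\sum t_{ij}(e_i-e_j).
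\end{equation}
Then $d_i>d_j$ for each of these pairs. Summing (\ref{cone}) over the indices at which $d$ is maximal, and then over those at which it is minimal, we get
\begin{equation}\label{max}
\|d\|_\infty\le\|u\|_\infty .
\end{equation}
For $u=0$, arguments of this kind go back to \cite{Clo}.

\begin{lemma}\label{iso}
$W$ is an isometry commuting with relabellings. On antisymmetric functions, $We^{-itH}=e^{-it|k|^2}W$.
\end{lemma}
\proof By (\ref{max}) with $u=0$, different chambers have orthogonal images. Equivariance is clear. In the ordering $(1,2,\dots)$, an antisymmetric $\Psi\in\cK$ satisfies
\begin{equation}\label{anti}
\Psi(k_1,k_2,\dots)=-G(k_2-k_1)\Psi(k_2,k_1,\dots),\qquad G(u)=\Pi^++\frac{1+iu}{1-iu}\Pi^- .
\end{equation}
If $\Psi$ is smooth with compact support, it follows that $\psi=W^*\Psi$ satisfies $\Pi^+\psi=0$ and $(\partial_2-\partial_1-1)\Pi^-\psi=0$ at $z_2=z_1+0$, and likewise on the other walls. These are the boundary conditions of $H$, so $HW^*\Psi=W^*|k|^2\Psi$. Such $\Psi$ form a core for $|k|^2$. It remains to exponentiate and take adjoints. \finproof

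\subsection{Asymptotic positions}

For disjoint sets $A$ and $J\ne\emptyset$, let $y^A_J$ act as $\frac i{2\pi N|J|}\sum_{j\in J}\partial_{k_j}$ in any ordering that starts with $A$ followed by $J$. This does not depend on the choice of that ordering. We write $y_j=y_j^\emptyset$. A particle crossing a set $B$ picks up $M^B_{1,1}(k_j)$, with its own spin as auxiliary space. Lemma \ref{charges} therefore gives
\begin{equation}\label{shift}
y_j^A-y_j^{A\cup B}=O(|B|/N),\qquad
e^{i\eta y_j}=e^{i\eta X^A_{1,1}(k_j)/N}e^{i\eta y_j^A}+o(1).
\end{equation}
The counterpart of (\ref{Oas}) for the particles is
\[
\cO_0(f,\eta)=\frac1N\sum_jf(k_j)e^{i\eta y_j}.
\]

\begin{lemma}\label{support}
Suppose that, on the support of $\phi$, the particles of $J$ lie to the left of $Nx$ and of all particles outside $A\cup J$. Then $W\phi$ belongs to the spectral subspace $\{y_J^A\le x/2\pi\}$. If they lie to the right of $Nx$ and of all particles of $A$, then $W\phi$ belongs to $\{y_J^A\ge x/2\pi\}$.
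\end{lemma}
\proof We may assume that $\phi$ is supported in one chamber. In the first case, passing to an ordering $(A,J,\dots)$ never moves a particle outside $J$ to the right of one in $J$. Each factor $e^{it(k_i-k_j)}$ in (\ref{R}) then lowers or preserves $\sum_{j\in J}z_j$. The second case is symmetric. \finproof

The next lemma is an exclusion principle for rapidities. It is $n$ times stronger than the one for free fermions with spin.

\begin{lemma}\label{pauli}
Let $g\in L^2(\RR)$ be a unit vector supported in $|k-k_0|\le\Delta<1/4$. Let $p_j$ project the variable $k_j$ onto $g$, in an ordering starting with $j$. Then $\sum_jp_j\le(1-4\Delta)^{-1}$ on the antisymmetric part of $\cK$.
\end{lemma}
\proof Let $\nu_N$ be the best bound valid for all such $g$. Then $\nu_1=1$. Moreover $\nu_N$ is the supremum of $N\langle g\otimes\Psi,\Lambda\,g\otimes\Psi\rangle$, where $\Lambda$ is the antisymmetrizer and $\Psi$ is a unit vector antisymmetric in the particles $2,\dots,N$, with the first spin as a spectator. Put $v_t=\int e^{-it(k_2-k_0)}\overline{g(k_2)}\Psi\,dk_2$. By (\ref{anti}), the quantity to be bounded equals
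\[
1-(N-1)\|\Pi^+v_0\|^2+2(N-1)\int_0^\infty e^{-t}\big(\|\Pi^-v_0\|^2-\|\Pi^-v_t\|^2\big)dt .
\]
We have $(N-1)\|v_t\|^2\le\nu_{N-1}$ and $(N-1)\|v_t-v_0\|^2\le t^2\Delta^2\nu_{N-1}$. Hence $\nu_N\le1+4\Delta\nu_{N-1}$. \finproof

Given an ordering $w$, we call the following operators \emph{elementary}: the $X^B_{a,s}(\lambda)/N$, with $B$ an interval of $w$ and $\lambda$ real; the $f(k_j)$, with $f\in C_c(\RR)$; and the translations of one variable $k_j$ of $\Psi_w$ by $O(1/N)$.

\begin{lemma}\label{elem}
Elementary operators commute up to $o(1)$. For every $w$, the operators $\cO_{a,s}(f,\eta)$ and $f(k_j)e^{i\eta y_j}$ can be approximated by polynomials in elementary operators, to any accuracy and uniformly in $w$ and large $N$. If $B\not\ni j$ is an interval of $w$ with $|B|=o(N)$, the polynomials can be chosen to act trivially on the rapidities and spins of $B$.
\end{lemma}
\proof By lemma \ref{charges}(i),(ii), an interval $B$ can be removed from a charge at a cost $O(1+|B|)$. With $B=\{j\}$ and lemma \ref{charges}(v), this proves the first statement. It also reduces the third statement to the second. For the second, use (\ref{blocks}) and (\ref{shift}) with a partition of unity in $\lambda$ or $k_j$. Since $\sigma^A=O(N)$, in an integral $\int g\sigma^A$ we may replace $g$ by a combination of Gaussians, shift the contour and take Riemann sums. \finproof

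\subsection{Projectors}

Let $1_A$ be the projector onto the configurations in which exactly the particles of $A$ lie to the left of $Nx$. Measuring $A$ changes an observable $T$ into
\[
\cP_xT=\sum_A1_AT1_A .
\]
There are $2^N$ terms, so they cannot be estimated one by one. The following theorem is the link between the spin chain and physical space.

\begin{theorem}\label{cut}
Let $\cO$ be a product of finitely many operators $\cO_0(f,\eta)$ and $\cO_{a,s}(f,\eta)$, and let $T=W^*\cO W$. Let $\psi$ be an antisymmetric unit vector with $\langle\psi,H\psi\rangle\le CN$. Then, for any $x_1,\dots,x_r$,
\[
\langle\psi,(T-\cP_{x_1}\cdots\cP_{x_r}T)\psi\rangle=o(1).
\]
\end{theorem}
\proof By the Lieb--Thirring inequality \cite{LT}, the particle density of $\psi$ satisfies $\int\varrho^3\le C'N$. Therefore
\begin{equation}\label{LT}
\text{an interval of length $l$ contains on average $O(l^{2/3}N^{1/3})$ particles.}
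\end{equation}
We shall use nothing else about the state. Since position measurements preserve (\ref{LT}), it suffices to treat one cut $x$.

Expand the factors $\cO_0$. Terms with a repeated index contribute $O(1/N)$. By symmetry, lemma \ref{elem} and (\ref{shift}), we may take $\cO=\cO'b$. Here $\cO'$ is a product of operators $\cO_{a,s}$, and $b$ is a product of functions and translations of $k_1,\dots,k_q$, acting in the orderings that start with $1,\dots,q$. We call these $q$ particles tagged.

\smallskip\noindent\emph{Step 1: $T$ hardly moves the untagged particles.} Let $\ell=\log^2N$. The integrand of (\ref{Oas}) is a sum of products of bounded rational functions of the individual $k_j$. Their poles $\zeta$ form a list of bounded length, counted with multiplicity and independent of $j$, with $|{\rm Im}\,\zeta|\ge\frac12$. Multiply the integrand by
\[
\prod_{j,\zeta}\big(1-e^{\pm i\ell(k_j-\zeta)}\big),
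\]
choosing the signs which make the exponentials small for real $k_j$. This removes the poles. Also multiply $\cO$ on the right by $\prod_{i\le q<j}(1-e^{-\ell}e^{i\ell(k_j-k_i)})$, and on the left by the complex conjugate. This truncates at $t=\ell$ the integrals (\ref{R}) that arise when the tagged particles are moved to the front. All these factors are scalars equal to $1+O(Ne^{-\ell/2})$. We thus obtain an operator $T'=T+o(1)$.

Between two chambers, $T'$ is a superposition of translations of the untagged positions, with coefficients acting on the remaining variables. These translations have the form (\ref{cone}), with pairs of untagged particles only and $\|u\|_\infty\le C\ell$. By (\ref{max}), for $j>q$ the bounded function $\theta\mapsto e^{i\theta z_j}T'e^{-i\theta z_j}$ has exponential type at most $C\ell$. By Bernstein's inequality, its second derivative is $O(\ell^2)$.

\smallskip\noindent\emph{Step 2: a rough measurement.} Let $l=N^{3/4}$, and let $\chi$ be a smooth real function of unit $L^2$ norm, rescaled to have support in $[-l,l]$. Put
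\[
\cC_jT=\int\chi(z_j-\hat z_j)\,T\,\chi(z_j-\hat z_j)\,d\hat z_j=\int e^{i\theta z_j}Te^{-i\theta z_j}|\hat\chi(\theta)|^2d\theta .
\]
The last measure is even, with variance $O(l^{-2})$. Hence $\cC=\prod_{j>q}\cC_j$ satisfies $\cC T'-T'=O(N\ell^2/l^2)=o(1)$. The contractions $\cC$ and $\cP_x$ commute, so we may measure the $\hat z_j$ first.

Given the outcome, the untagged particles split into the sets $A_-=\{\hat z_j<Nx-l\}$ and $A_+=\{\hat z_j>Nx+l\}$, and a remainder $B$. The particles of $A_-$ are certainly to the left of the cut and those of $A_+$ to the right. By (\ref{LT}), $|B|\le N^{9/10}$ with probability tending to one. For fixed $\epsilon>0$, we may also assume that the tagged particles are at distance at least $\epsilon N$ from the cut. This costs $O(\epsilon^{1/3})$, and we let $\epsilon\to0$ at the end. Let $\phi$ be a vector with these properties.

\smallskip\noindent\emph{Step 3: the sides of the tagged particles.} Split $\phi$ into $2^q$ pieces according to these sides. Suppose that particle $i$ is on the left in $\phi'$ and on the right in $\phi''$, and let $y=y_i^{A_-}$. By lemma \ref{support}, $W\phi''\in\{2\pi y\ge x+\epsilon\}$. Likewise $W\phi'\in\{2\pi y_i^{A}\le x-\epsilon\}$, where $A$ is the complement of $A_+\cup\{i\}$. By (\ref{shift}), $y-y_i^A=o(1)$. Applying a smooth step function to both operators, we see that $W\phi'$ is within $o(1)$ of $\{2\pi y\le x\}$.

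Take a Schwartz function $\varphi$ with integral one and Fourier transform supported in $(-\epsilon/2\pi,\epsilon/2\pi)$. By lemma \ref{elem},
$\cO=\int\varphi(\eta)e^{i\eta y}\cO e^{-i\eta y}d\eta+o(1)$.
The integral does not connect the two spectral subspaces, so $\langle\phi'',T\phi'\rangle=o(1)$. The same holds with $\phi'$ and $\phi''$ exchanged. We may thus assume that each tagged particle is on a definite side, and we add it to $A_-$ or $A_+$.

\smallskip\noindent\emph{Step 4: the sides of the particles of $B$.} Write $\phi=\sum\phi_{B'}$, where $B'\subset B$ is the part of $B$ on the left of the cut. Use an ordering $(A_-,B,A_+)$. By lemma \ref{elem}, we may replace $\cO$ by an operator acting trivially on the variables of $B$. The error is small in norm, both for $T$ and for $\cP_xT$.

Let $B'\ne B''$, say $J=B'\setminus B''\ne\emptyset$, and put $A=A_-\cup(B'\cap B'')$. By lemma \ref{support}, $W\phi_{B'}$ and $W\phi_{B''}$ lie in complementary spectral subspaces of $y_J^A$. In our ordering $y_J^A$ acts only on the variables of $B$, so it commutes with the new $\cO$. All cross terms therefore vanish. \finproof

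\section{Hydrodynamic equations}\label{eqs}

\subsection{Integrated form}

The index $\alpha$ takes the value $0$, for particles, and the values $(a,s)$, for strings. We call \emph{data} a family of measurable functions $\Phi_\alpha(y,\lambda)\ge0$, nondecreasing and $1$-Lipschitz in $y$, such that
\[
\Phi_{a,s}(0,\lambda)=\Phi_0(-\infty,k)=0,\qquad\int(1+k^2)m(k)dk<\infty,\quad m:=\Phi_0(+\infty,\cdot).
\]
For given $t$ and $x$, the unknowns are functions $h_\alpha$ and $\xi_{a,s}$ of the rapidity, with $0\le\xi_{a,s}\le K_{a+s}*h_0$. They represent the particles, strings and charges to the left of $x$. With $\xi_{0,s}=K_s*h_0$ and $\xi_{n,s}=\xi_{a,0}=0$, the equations are
\begin{gather}
\xi_{a,s}=\mathsf s*(h_{a,s}+\xi_{a,s+1}+\xi_{a,s-1}),\label{e1}\\
Y_0=\frac x{2\pi}+\xi_{1,1},\qquad Y_{a,s}=\xi_{a+1,s}+\xi_{a-1,s}-\xi_{a,s+1}-\xi_{a,s-1},\label{e2}\\
h_0(k)=\Phi_0\Big(Y_0(k)-\frac{kt}\pi,\,k\Big),\qquad h_{a,s}(\lambda)=\Phi_{a,s}\big(Y_{a,s}(\lambda),\lambda\big).\label{e3}
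\end{gather}
This is a nested version of the fixed point equation of \cite{HD}.

\begin{lemma}\label{stab}
Consider solutions at $(t,x)$ and $(t',x')$ with the same data, and denote their differences by $\delta h$, $\delta\xi$. Put $y=Y_0-\frac{kt}\pi$, $d=\frac{x'-x}{2\pi}-\frac{k(t'-t)}\pi$ and $e(k)=\Phi_0(y+d,k)-\Phi_0(y,k)$. Then
\[
\|\delta h_0\|_2\le n\|e\|_2,\qquad\|\delta\xi_{a,s}\|_2+\|\delta h_{a,s}\|_2\le C_s\|e\|_2 .
\]
In particular the solution is unique, it is continuous in $(t,x)$, and the set where it exists is closed.
\end{lemma}
\proof Let $v_s(\omega)\in\CC^{n-1}$ be the Fourier transform of $(\delta\xi_{a,s})_a$, so that $v_0=0$. Let $\zeta=e^{-|\omega|/2}$. Let $\mathsf C$ be the tridiagonal matrix with $\zeta+\zeta^{-1}$ on the diagonal and $-1$ next to it, and write $|v|_{\mathsf C}^2=\langle v,\mathsf Cv\rangle$. It dominates the Cartan matrix of $sl_n$. Hence it is uniformly positive, and $|v|^2_{\mathsf C}$ is at least $\frac n{n-1}$ times the squared modulus of the first entry of $v$.

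The transforms of $\delta h_{\cdot,s}$ and of $\delta Y_{\cdot,s}-\delta h_{\cdot,s}$ are
\[
p_s=(\zeta+\zeta^{-1})v_s-v_{s+1}-v_{s-1},\qquad q_s=\zeta^s\,\widehat{\delta h_0}\,(1,0,\dots,0)-\mathsf Cv_s .
\]
Since $\Phi_{a,s}$ is nondecreasing and $1$-Lipschitz, $\int\langle p_s,q_s\rangle\,d\omega\ge0$. The bounds $\xi_{a,s}\le K_{a+s}*h_0$ and $h_{a,s}\le|Y_{a,s}|$ show that $v_s$, $q_s$, and hence $\mathsf Cv_s$, tend to zero in $L^2$ as $s\to\infty$. We may therefore sum by parts over $s$, with no contribution from infinity:
\[
\int\zeta^{-1}\sum_{s\ge0}|v_{s+1}-\zeta v_s|_{\mathsf C}^2\,\frac{d\omega}{2\pi}\le\int\delta\xi_{1,1}\,\delta h_0\,dk .
\]
The term $s=0$ gives $\|\delta\xi_{1,1}\|_2\le\frac{n-1}n\|\delta h_0\|_2$. By (\ref{e3}), $|\delta h_0|\le|\delta\xi_{1,1}|+|e|$, which proves the first bound. The other terms bound the $v_s$ recursively, and $|\delta h_{a,s}|\le|\delta Y_{a,s}|$. The last statements follow from $\|e\|_2^2\le\int|d|\,m\,dk$ and $h_0\le m$. \finproof

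\subsection{Differential form}

Equation (\ref{e1}) is solved by
\[
\xi_{a,s}=\sum_{s'\ge1}A_{ss'}*h_{a,s'},\qquad A_{ss'}=\sum_{j=1}^{\min(s,s')}K_{|s-s'|+2j-1}.
\]
Indeed, this series is the smallest nonnegative solution, and the homogeneous recursion has no nonzero solution bounded in $L^1$. So (\ref{e2}) reads $Y_\alpha=\frac x{2\pi}\delta_{\alpha0}+(\mathsf Th)_\alpha$, where $\mathsf T$ is the scattering kernel of the Bethe--Takahashi equations.

\begin{theorem}\label{euler}
Suppose that (\ref{e1})--(\ref{e3}) has a solution for all $(t,x)$, with $\xi_{1,1}$ nondecreasing in $x$. Then $\rho_\alpha=\partial_xh_\alpha$ and $j_\alpha=-\partial_th_\alpha$ are square integrable, locally in time. There are occupation numbers $\vartheta_\alpha(t,x,\lambda)\in[0,1]$ such that, in the sense of distributions,
\begin{equation}\label{GHD}
\partial_t\rho_\alpha+\partial_xj_\alpha=0,\qquad
\rho_\alpha=\vartheta_\alpha\Big(\frac{\delta_{\alpha0}}{2\pi}+(\mathsf T\rho)_\alpha\Big),\qquad
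j_\alpha=\vartheta_\alpha\Big(\frac{2k\,\delta_{\alpha0}}{2\pi}+(\mathsf Tj)_\alpha\Big).
\end{equation}
\end{theorem}
\proof In lemma \ref{stab}, $y$ grows with $x$ at rate at least $1/2\pi$. Also $\int|\Phi_0(y+d,k)-\Phi_0(y,k)|^2dy\le d^2m(k)$. For fixed increments $x'-x$ and $t'-t$, it follows that
\[
\int\|e\|_2^2\,dx\le C\big(|x'-x|^2+|t'-t|^2\big).
\]
So the difference quotients of $h_\alpha$ and $\xi_{a,s}$ are bounded in $L^2$. It remains to apply to (\ref{e3}) the chain rule for a Lipschitz function of a Sobolev function, with $\vartheta_\alpha=\partial_y\Phi_\alpha$. \finproof

These are the equations of generalized hydrodynamics. Where the density of states is positive, they give $j_\alpha=v_\alpha^{\rm eff}\rho_\alpha$, the effective velocity being the ratio of the two brackets.

\section{Hydrodynamic limit}\label{limit}

\subsection{Main theorem}

Let $\psi_N$ be antisymmetric unit vectors with
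\begin{equation}\label{hyp}
\langle\psi_N,H\psi_N\rangle\le CN,\qquad\|z_1\psi_N\|\le CN .
\end{equation}
They may take values in an additional Hilbert space, so that mixed states are included. Macroscopic lengths and times are measured in units of $N$.

For $-\infty\le x<x'<\infty$, the \emph{local observables} of $(x,x')$ are defined as follows. One determines the set $A$ of particles in $(Nx,Nx')$ and discards the others. For the remaining gas, through its own Bethe transform, one measures one of the conserved quantities
\begin{equation}\label{obs}
\frac1N\sum_{j\in A}f(k_j)\quad(f\in C_b(\RR)),\qquad\frac1NX^A_{a,s}(\lambda).
\end{equation}
The first is the local rapidity distribution, which has been measured in this way for bosons \cite{Dub}. For $f=1$ it counts the particles in the interval.

\begin{theorem}\label{main}
Assume (\ref{hyp}). Suppose that, in the states $\psi_N$, each local observable of each half-line $(-\infty,x)$ converges in probability to a constant. Then these limits determine data $\Phi$ through (\ref{e1})--(\ref{e3}) at $t=0$. With these data, the system has a unique solution for all $(t,x)$, and this solution satisfies (\ref{GHD}). For every $t\in\RR$ and $x<x'$, in the states $e^{-iNtH}\psi_N$ the observables (\ref{obs}) converge in probability to
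\[
\int f(k)\big(h_0(t,x',k)-h_0(t,x,k)\big)dk,\qquad\xi_{a,s}(t,x',\lambda)-\xi_{a,s}(t,x,\lambda).
\]
Under (\ref{hyp}) alone, the same holds along a subsequence, with random data $\Phi$ and convergence in law.
\end{theorem}
\proof We use the following consequence of the Gelfand--Naimark theorem, applied to bounded sequences of operators modulo null sequences. Suppose that countably many such sequences and their adjoints commute up to $o(1)$. Then, in any given states and along a subsequence, their joint moments converge to those of bounded random variables. Identities and inequalities valid up to $o(1)$ hold almost surely in the limit. Lemma \ref{elem} provides the commutativity for all the families below. Test functions range over countable dense sets, and by superposition in $\eta$ we may replace $e^{i\eta y}$ by a Schwartz function of $y$.

\smallskip\noindent\emph{Step 1: conserved data.} Choose a subsequence along which all the $\cO_\alpha$ converge jointly in the states $W\psi_N$. The limits of the $\cO_0$ define a random positive measure $\mu(dy,dk)$ of mass at most one. The energy bound gives tightness of $k_1$ and $\mathbb E\int k^2d\mu<\infty$. Tightness of $y_1$ follows from (\ref{hyp}), lemma \ref{support} and $y_1-y_1^{\{2,\dots,N\}}=O(1)$. So $\mu$ has mass one.

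Let $g$ be a smooth unit vector supported in $[-1,1]$, and put
\[
g_{y,k}(k')=N^{1/4}g\big(\sqrt N(k'-k)\big)e^{-2\pi iNyk'} .
\]
For nonnegative test functions $f$, $\varphi$, one has
\[
f(k_j)\varphi(y_j)=N\iint f(k)\varphi(y)\,|g_{y,k}\rangle\langle g_{y,k}|\,dy\,dk+o(1).
\]
Lemma \ref{pauli} then shows that $\mu\le dy\,dk$. Hence $\mu=\partial_y\Phi_0\,dy\,dk$, with $\Phi_0$ as in section \ref{eqs}.

By lemma \ref{iso}, the evolution up to time $Nt$ fixes the $\cO_{a,s}$ and changes $y_j$ into $y_j+k_jt/\pi$. The joint limit therefore exists at every time. The only change is that $\mu$ becomes $\mu_t=\partial_y\Phi_0(y-kt/\pi,k)\,dy\,dk$.

\smallskip\noindent\emph{Step 2: cutting.} Fix $t$ and $x_1<\dots<x_r$. Determine in which of the $r+1$ cells each particle lies, and apply $W$ to each outcome. Order the particles cell by cell, and by their labels inside a cell. In this ordering, $W$ is the tensor product of the Bethe transforms of the cells. The rapidities and charges of a cell are thus exactly its local observables. By theorem \ref{cut}, the joint limit law of the $\cO_\alpha$ is still that of step 1.

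Subdivide each cell dyadically into nearly equal parts. This gives initial segments $A_\theta$, for dyadic $\theta\in[0,r+1]$, where $A_p$ consists of the first $p$ cells. Along a further subsequence, jointly with the $\cO_\alpha$, the quantities
\[
\frac1N\sum_{j\in A_\theta}\delta_{k_j},\qquad\frac1NX^{A_\theta}_{a,s},\qquad
\frac1N\sigma^{A_\theta}_{a,s},\qquad\frac1N\sigma^{t,A_\theta}_{a,s}
\]
converge to limits $h_0^\theta$, $\xi^\theta_{a,s}$, $h^\theta_{a,s}$, $Y^\theta_{a,s}$. The first and third are tested against functions of the rapidity. By (\ref{deconv}) and lemma \ref{charges}(i), these limits satisfy (\ref{e1}), the second equation of (\ref{e2}) and $0\le\xi_{a,s}\le K_{a+s}*h_0$. By lemma \ref{charges}(ii), so do their increments in $\theta$.

\smallskip\noindent\emph{Step 3: the strings.} The function $Y^\theta_{a,s}$ is Lipschitz in $\theta$. By lemma \ref{strings}, the increments satisfy $0\le\Delta h_{a,s}\le\Delta Y_{a,s}$. Hence, for almost every $\lambda$,
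\[
h^\theta_{a,s}(\lambda)=\Phi_{a,s}\big(Y^\theta_{a,s}(\lambda),\lambda\big),
\]
where $\Phi_{a,s}(\cdot,\lambda)$ is nondecreasing and $1$-Lipschitz, and is extended by constants outside the range of $Y_{a,s}$. Letting $\delta\to0$ in theorem \ref{spin}, we find that the limit of $\cO_{a,s}(f,\eta)$ is
\[
\iint f(\lambda)e^{i\eta y}\,\partial_y\Phi_{a,s}\,dy\,d\lambda .
\]
So $\Phi_{a,s}$ is determined by the conserved quantities of step 1. The law of $\Phi$ therefore depends neither on $t$ nor on the cuts.

\smallskip\noindent\emph{Step 4: the particles.} Let $A=A_p$ and $Y_0=x_p/2\pi+\xi^p_{1,1}$. Restricting the sum in $\cO_0$ to $j\in A$ and to $j\notin A$ gives, along a further subsequence, a decomposition $\mu_t=\mu^-+\mu^+$ into positive measures. By tightness, the $k$-marginal of $\mu^-$ is $h_0^p$.

By lemma \ref{support}, the cut state lies in $\{y_j^{A\setminus j}\le x_p/2\pi\}$ for $j\in A$, and in $\{y_j^A\ge x_p/2\pi\}$ for $j\notin A$. Since $X^{A\setminus j}=X^A+O(1)$, relation (\ref{shift}) shows that $\mu^-$ is supported in $\{y\le Y_0(k)\}$ and $\mu^+$ in $\{y\ge Y_0(k)\}$. As $\mu_t$ has a density, we conclude that $h_0^p=\Phi_0(Y_0-kt/\pi,k)$.

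\smallskip\noindent\emph{Step 5: conclusion.} The limits at $\theta=p$ solve (\ref{e1})--(\ref{e3}) at $(t,x_p)$. By lemma \ref{stab} they are functions of $\Phi$, so the further subsequences were not needed. The local observables converge to their increments, by lemma \ref{charges}(ii). Almost surely the solution exists for rational $(t,x)$, hence for all $(t,x)$. Moreover $\xi_{1,1}$ is nondecreasing in $x$, so theorem \ref{euler} applies. This proves the last statement of the theorem.

It remains to see that the solution at $t=0$ determines $\Phi$. The functions $h_0$ and $\xi_{a,s}$ determine $h_{a,s}$ and $Y_\alpha$. By (\ref{e1}) and lemma \ref{stab}, $Y_\alpha$ is continuous in $x$ at each rapidity. Since $Y_0$ takes all real values, $\Phi_0$ is determined. By the bounds on increments in steps 2 and 3, the mass of $(a,s)$-strings on either side of $x$ is at most twice that of the particles there. So $h_{a,s}$ runs from $0$ to $\Phi_{a,s}(+\infty,\cdot)$ as $x$ runs over $\RR$, and (\ref{e3}) determines the monotone function $\Phi_{a,s}$.

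If the initial limits are constants, $\Phi$ is therefore deterministic and the same for all subsequences. This gives convergence in probability of the whole sequence. \finproof

\subsection{Examples}

\subsubsection{Product states}

Let $\psi_N$ satisfy (\ref{hyp}) and be an antisymmetrized product of arbitrary states living in disjoint intervals of length $o(N)$. In step 2 above, non-adjacent cells are then independent. The variance of $\xi_{a,s}(0,x,\lambda)$, or of $\int fh_0(0,x,\cdot)$, is thus bounded by a constant times the expected sum of the squared masses of the cells. This tends to zero as the cuts are refined. Every subsequential limit is therefore deterministic, however far from equilibrium the factors may be.

\subsubsection{Spin $1/2$}

For $n=2$ we drop the index $a$. The kernel is
\[
(\mathsf T\rho)_0=\sum_{s\ge1}K_s*\rho_s,\qquad
(\mathsf T\rho)_s=K_s*\rho_0-\sum_{s'\ge1}(A_{s+1,s'}+A_{s-1,s'})*\rho_{s'},
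\]
and (\ref{GHD}) is the system proposed for the Yang--Gaudin gas in \cite{YG}.

\section*{Conclusion and outlooks}

We have shown that the Yangian, together with the asymptotic positions, determines the Euler-scale motion of the repulsive Fermi gas with any number of components (theorems \ref{spin} and \ref{main}). No Bethe equation was solved. The nonnegativity of the densities of strings and of holes, usually read off from the string hypothesis, follows from an operator inequality valid for every finite chain (lemma \ref{strings}).

Our observables are invariant under $U(n)$, so the orientation of the local magnetization is not followed. We have not treated bosons or external potentials, and we give no rate of convergence. It would be natural to extend the method to the $B_N$-type Hamiltonian of \cite{CC}, where the string operators should come from the reflection algebra.

\end{document}
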